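\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sm}{\setminus}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\vH}{\vec{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\rs}[2]{#1\langle #2\rangle}
\newcommand{\Solve}{\text{\normalfont\textsc{Solve}}}
\newcommand{\Stage}{\text{\normalfont\textsc{Stage}}}
\newcommand{\RAR}{\emph{Random-Action-Removal}}
\newcommand{\SAR}{\emph{Sample-and-Release}}

\title{Breaking the square-root barrier for finding sinks\\ of non-binary AUSOs}
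\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}
\noindent
We give a faster randomized algorithm for finding the sink of an Acyclic Unique Sink Orientation (AUSO) of a non-binary hypercube with $n$ states and $m\ge 2n$ actions. For every fixed $\varepsilon>0$, the expected number of vertex queries is
\[ e^{O(n^{\sqrt2-1+\varepsilon})}\cdot\ln m\;,\qquad\text{where } \sqrt2-1=0.4142\ldots \]
This improves the exponent of $n$ in the $e^{O(\sqrt{n\ln(m/n)})}$ bound that Zwick (2026) proved for the \RAR\ algorithm. For binary AUSOs, it improves the $e^{\sqrt{(2+o(1))n}}$ bound of Hansen and Zwick (2026).

The algorithm fixes a random set of actions and then searches for a small subset of them whose release guarantees substantial progress. There are exponentially many candidate subsets, but a sampling argument shows that almost all of them can be dealt with by very cheap recursive calls. Nesting such searches at increasing sampling rates leads to a linear recurrence for the exponents, whose solution gives the constant $\sqrt2-1$.
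\end{abstract}

\section{Introduction}

Acyclic Unique Sink Orientations (AUSOs) describe optimization problems in which one action has to be chosen in each of $n$ states, and in which local optimality implies global optimality in every subproblem. The strategies of one player in a turn-based stochastic game are a standard example. An algorithm learns about an AUSO by querying a vertex, i.e., a choice of actions, and seeing which single switches improve it. The task is to find the optimal vertex, called the sink, with few queries. The binary case was studied by Szab\'o and Welzl~\cite{SW01}, and the non-binary case by G\"artner, Morris and R\"ust~\cite{GMR08}.

The known subexponential algorithms for this task descend from the randomized pivoting rules of Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW96}. These rules were adapted to games by Ludwig~\cite{Lud95} and by Bj\"orklund and Vorobyov~\cite{BV05}. For binary AUSOs, G\"artner~\cite{Gar02} proved a bound of $e^{2\sqrt n}$, which Hansen and Zwick~\cite{HZ26} recently lowered to $e^{\sqrt{(2+o(1))n}}$. For AUSOs with $m\ge 2n$ actions, Zwick~\cite{Zwi26} proved that the \RAR\ algorithm visits, in expectation, at most
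\begin{equation}\label{eq:zwick}
(m-n)\,e^{2\sqrt{n\,\Phi(m/n-2)}}
\end{equation}
vertices, where $\Phi\ge1$ and $\Phi(\alpha)\sim\ln\alpha$ as $\alpha\to\infty$. A bound of the form $e^{O(\sqrt{n\ln(m/n)})}$ also follows from~\cite{HZ15}. When $m$ is large, Clarkson's method~\cite{Cla95} reduces the number of actions to $O(n^2)$; see~\cite{GMRS08}. All these bounds are $e^{\Omega(\sqrt n)}$. In the other direction, Balig\'acs, Disser and Mosis~\cite{BDM26} showed that $n^{\Omega(\log n)}$ queries are needed even in the binary case.

We show that the square root is not the right answer.

\begin{theorem}\label{T:main}
For every fixed $\varepsilon>0$ there is a randomized algorithm that always finds the sink of an AUSO with $n$ states and $m\ge2n$ actions, and whose expected number of queries is at most
\[ e^{O(n^{\sqrt2-1+\varepsilon})}\cdot\ln m\;. \]
\end{theorem}

For small $\varepsilon$ and large $n$, this is below~\eqref{eq:zwick} for every $m$. The algorithm, which we call \SAR, differs from \RAR\ and does not follow a single directed path. Through the reduction described in~\cite[Section~3]{Zwi26}, the theorem also bounds the number of strategies that have to be examined to solve a non-degenerate turn-based stochastic game, whatever its rewards and probabilities. For games whose numbers are given in binary, quasi-polynomial algorithms have recently been announced~\cite{Ope26,SF26}. They use the numerical structure of the game, which an AUSO does not have.

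In outline, the algorithm works as follows. We measure the difficulty of a subproblem by a potential that is initially $O(n/k)$, where $k$ is a parameter. Our aim is to reduce a subproblem to polynomially many subproblems whose potential is smaller by~$1$. More generally, we can afford $n^{O(x)}$ subproblems whose potential is smaller by~$x$. The total cost is then roughly $n^{O(n/k)}$.

Fixing $k$ actions lowers the potential by~$1$. The difficulty is in releasing them again. The frozen-states argument behind \RAR\ shows that about $n/k$ random actions can be released cheaply, one by one. This suffices only for $k\approx\sqrt n$. To go further, we show that a larger random set $I$ of fixed actions contains a small subset $C^*$ such that, once $C^*$ is released and the resulting subcube is solved, the rest of $I$ can be released by one cheap call. We do not know $C^*$, so we treat all small subsets of $I$ as candidates. We release the union of a random sample of candidates and solve the resulting subcube. After that, a typical candidate $C$ can be handled by a chain of calls so cheap that we can try them for all candidates. This halves the expected number of remaining candidates.

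The existence of $C^*$ requires that a smaller random set of actions was fixed before $I$. The larger this earlier set is, the smaller $C^*$ is. The earlier set, in turn, has to be released, which we do by another search of the same kind. With $s=1,2,3,\ldots$ nested searches we get the exponents $\frac37,\frac5{12},\frac{17}{41},\ldots$, and these tend to $\sqrt2-1$.

Several ingredients come from earlier work. Counting active actions is the idea behind the analyses in~\cite{Kal92,MSW96,Zwi26}. The halving of the candidates follows Clarkson~\cite{Cla95}, with a symmetry argument as in the sampling lemma of G\"artner and Welzl~\cite{GW01}. The counting step in the proof of Lemma~\ref{L:few} is in the spirit of Clarkson and Shor~\cite{CS89} and of the encoding arguments in~\cite{ALWZ21,PP24}. The reduction to the binary case combines two known techniques.

\subsection*{Paper organization}

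Section~\ref{S:auso} contains the definitions, and Section~\ref{S:reduce} reduces the problem to binary AUSOs. The algorithm is described in Section~\ref{S:alg}. In Section~\ref{S:analysis} we define the potential and bound the failure probability of a recursive call, using two lemmas on random sets that are proved in Section~\ref{S:lemmas}. In Section~\ref{S:rec} we count the queries, choose the parameters and prove Theorem~\ref{T:main}. Section~\ref{S:concl} discusses what remains open.

\section{Acyclic Unique Sink Orientations (AUSOs)}\label{S:auso}

Let $A_1,\ldots,A_n$ be disjoint finite sets, each of size at least two. The elements of $A_i$ are the \emph{actions} of \emph{state}~$i$. We write $\cA=\bigcup_iA_i$ and $m=|\cA|$. A \emph{vertex} is a set consisting of one action of each state, and two vertices are adjacent if they differ in one state. The resulting graph is a \emph{hypercube}. It is \emph{binary} if $m=2n$.

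Let $\vH$ be an orientation of this graph. If $X\subseteq\cA$ meets every $A_i$, the vertices contained in $X$ induce a \emph{subcube} $\vH[X]$. We call $\vH$ an \emph{AUSO} if it has no directed cycle and each subcube has exactly one sink. An action $b\notin\ba$ is \emph{improving} for a vertex $\ba$ if the edge between $\ba$ and its neighbor that contains $b$ leaves~$\ba$. A \emph{query} to $\ba$ returns all its improving actions. A vertex $\ba\subseteq X$ is thus the sink of $\vH[X]$ if and only if $X$ contains no action that is improving for~$\ba$.

For the analysis only, we fix an injective integer-valued function $f$ on the vertices that increases along every edge. The vertex that maximizes $f$ in a subcube has no outgoing edge there, so it is the sink of that subcube.

\section{From non-binary to binary AUSOs}\label{S:reduce}

The next lemma combines the product construction of~\cite{SW01,GMR08} with Clarkson's reweighting method~\cite{Cla95,GMRS08}. We include a proof for completeness.

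\begin{lemma}\label{L:reduce}
Suppose that some algorithm finds and queries the sink of every binary AUSO with at most $n$ states, using at most $Q$ queries in expectation. Then the sink of every AUSO with $n$ states and $m$ actions can be found using $O(n\ln m)\cdot Q^{\lceil\log_2(2n^2+1)\rceil}$ queries in expectation.
\end{lemma}

\begin{proof}
We first show, by induction on $d$, that $Q^d$ expected queries suffice to find and query the sink of a subcube with at most $2^d$ actions per state. This is clear for a subcube with one vertex. Otherwise, split the actions of each state that has at least two of them into two nonempty parts of size at most $2^{d-1}$. Each choice $x$ of one part per split state defines a smaller subcube. Let $\bv(x)$ be its sink. The choices $x$ form a binary hypercube, which we orient acyclically towards larger values of $f(\bv(x))$.

The subcubes of two adjacent choices $x,x'$ together form a subcube. Hence $x\to x'$ if and only if $\bv(x)$ is not the sink of this union, i.e., if and only if $\bv(x)$ has an improving action in the part chosen by $x'$ and not by $x$. It follows that if $x$ is a sink of a subcube of the binary hypercube, then $\bv(x)$ is the sink of the corresponding subcube of $\vH$, so $x$ is unique. We have thus defined a binary AUSO. A query to $x$ is answered by finding and querying $\bv(x)$, at expected cost at most $Q^{d-1}$. This completes the induction.

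Now fix a vertex $\ba$ and give every action weight $1$. In each round, draw $2n^2$ actions independently, with probabilities proportional to their weights. Let $X$ consist of these actions and those of $\ba$, and find and query the sink $\bv$ of $\vH[X]$. If $\bv$ has no improving action, stop. Otherwise, double the weights of its improving actions.

Suppose that $2n^2+1$ actions are drawn instead. Call a draw \emph{essential} if it is improving for the sink determined by $\ba$ and the other draws. An essential draw differs from all other draws and belongs to the sink determined by $\ba$ and all the draws. So at most $n$ draws are essential. By symmetry, the improving actions of $\bv$ carry an expected fraction of at most $n/(2n^2+1)<1/(2n)$ of the weight. The expected total weight after $i$ rounds is therefore at most $me^{i/(2n)}$.

Let $\bs$ be the sink of $\vH$. If $\bv\neq\bs$, then $\bv$ is not the sink of $\vH[\bv\cup\bs]$, so the weight of some action of $\bs$ is doubled. After $i$ unsuccessful rounds the total weight is thus at least $2^{i/n}$. By Markov's inequality, this has probability at most $me^{i/(2n)}2^{-i/n}\le me^{-i/(6n)}$. The expected number of rounds is $O(n\ln m)$.
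\end{proof}

\section{The \SAR\ algorithm}\label{S:alg}

From now on $\vH$ is a binary AUSO, so $|\cA|=2n$. For $F\subseteq\cA$, let $\vH_F$ be the subcube formed by the vertices that contain $F$, and let
\[ h(F)\;=\;\max\{f(\bu)\mid F\subseteq\bu\}\;, \]
with $h(F)=-\infty$ if no vertex contains $F$. The function $h$ is non-increasing in $F$. We say that the actions of $F$ are \emph{fixed} in $\vH_F$. To \emph{release} an action is to delete it from $F$.

For $X\subseteq\cA$ and $q\ge0$, let $\rs{X}{q}$ be a random subset of $X$ that contains each element independently with probability $1-e^{-q}$. The union of independent copies of $\rs Xq$ and $\rs X{q'}$ is distributed as $\rs X{q+q'}$.

\subsection{Parameters}

The number of stages $s\ge1$ is a constant. We assume that $n$ is sufficiently large in terms of $s$; for smaller $n$ the algorithm queries all vertices. Let $\ell=\lceil\ln n\rceil+2$. The algorithm uses a real number $k\ge1$ and sampling rates
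\begin{equation}\label{eq:rates}
\frac1{\ell k}\;=\;p_0\;\le\;p_1\;\le\;\cdots\;\le\;p_s\;=\;\frac{\ell k}{n}\;\le\;\frac12\;.
\end{equation}
We set $\sigma_0=0$ and, for $1\le j\le s$,
\begin{equation}\label{eq:params}
q_j=\ell^3p_j\;,\qquad
c_j=\left\lceil\frac{2q_j}{p_{j-1}}\bigl(q_jk+(\sigma_{j-1}+1)\ell\bigr)\right\rceil\;,\qquad
\sigma_j=16\,\ell c_j^2\;.
\end{equation}
The parameters are \emph{admissible} if~\eqref{eq:rates} holds and $\sigma_j\le k$ for all $j$. In that case $\ell^2\le c_j\le n$. We choose admissible parameters in Section~\ref{S:rec}.

\subsection{Small subcubes and merging}

A subcube $\vH_F$ is \emph{small} if $|F|\ge n/3$. It is then a binary AUSO with at most $2n/3$ states, and we find its sink by running the whole algorithm on it, with its own parameters.

The algorithm cannot compare the values of $f$ at two given vertices. The following operation serves as a substitute. The pairwise Hamming distances of three vertices sum to at most $2n$, so two of them, say $\bu$ and $\bu'$, satisfy $|\bu\cap\bu'|\ge n/3$. We may replace these two by the sink of the small subcube $\vH_{\bu\cap\bu'}$. To \emph{merge} a list of vertices, we repeat this until at most two vertices are left. Merging does not decrease the maximum of $f$ over the list. If all listed vertices lie in $\vH_F$, then so do the remaining ones.

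\subsection{The recursive procedures}

The procedure $\Solve_r(J,\ba)$ receives an integer \emph{budget} $r$, a set $J$ of fixed actions, and a vertex $\ba\supseteq J$. It either returns the sink of $\vH_J$ or fails.

\begin{enumerate}
\item Query $\ba$, and return it if it is the sink of $\vH_J$. Otherwise, if $r<0$, fail. Otherwise, if $\vH_J$ is small, find and return its sink.
\item Let $\bb$ be an out-neighbor of $\ba$ in $\vH_J$, and let $V=\bb\sm J$. Note that $|V|>2n/3$.
\item Make up to $n^2$ independent attempts of the following form, and fail if none succeeds.
\begin{enumerate}
\item Sample $I=\rs V{p_0}$, and list its actions in uniformly random order as $a_1,\ldots,a_d$. Let $J_i=J\cup\{a_1,\ldots,a_i\}$.
\item Let $\bu_d=\Stage_1(J_d)$. For $i=d,\ldots,1$, let $\bu_{i-1}=\Solve_{r-1}(J_{i-1},\bu_i)$.
\item Abandon the attempt as soon as one of these calls fails. If none does, return $\bu_0$.
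\end{enumerate}
\end{enumerate}

The procedures $\Stage_1,\ldots,\Stage_{s+1}$ share the variables $r,J,\bb,V$ of the enclosing call of $\Solve$. Each receives a set $F$ with $J\subseteq F\subseteq\bb$, and either returns the sink of $\vH_F$ or fails. The last one is
\[ \Stage_{s+1}(F)\;=\;\Solve_{r-1}(F,\bb)\;. \]
For $1\le j\le s$, the procedure $\Stage_j(F)$ makes up to $n^2$ independent attempts of the following form, and fails if none succeeds.

\begin{enumerate}
\item Sample $I=\rs V{p_j}$. For $S\subseteq I$, write $F_S=F\cup(I\sm S)$. Initialize the family of \emph{candidates} as $\cC=\{C\subseteq I\mid |C|\le c_j\}$, and start an empty list of vertices.
\item Perform $2n$ rounds, stopping early if $\cC$ becomes empty. In each round:
\begin{enumerate}
\item Draw $16\ell c_j$ members of $\cC$ independently and uniformly, and let $S$ be their union. Note that $|S|\le\sigma_j$.
\item Call $\Stage_{j+1}(F_S)$. If it fails, end the round. Otherwise, declare $\emptyset$ \emph{resolved} in this round, and let $\bu(\emptyset)$ be the returned sink.
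\item Go over all nonempty $C\subseteq I$ with $|C|\le c_j$, whether or not they are still in $\cC$, in order of increasing size. For each $C'\subsetneq C$ resolved in this round, call
\[ \Solve_{r-|C|}\bigl(F_{S\cup C},\,\bu(C')\bigr)\;. \]
If one of these calls succeeds, declare $C$ resolved, and let $\bu(C)$ be the returned sink.
\item For each $C$ resolved in this round, add $\bu(C)$ to the list and delete $C$ from $\cC$.
\end{enumerate}
\item Merge the list, and call $\Solve_{r-1}(F,\bu)$ for each remaining vertex $\bu$. If one of these calls succeeds, return its result.
\end{enumerate}

The \SAR\ algorithm picks any vertex $\ba$ and repeats $\Solve_{r_0}(\emptyset,\ba)$ until it succeeds, where
\[ r_0=\lceil(2s+3)n/k\rceil\;. \]
Every recursive call of $\Solve$ has a smaller budget and receives a vertex of the subcube that it is asked to solve. By induction, a call that does not fail returns the correct sink.

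\section{Analyzing the \SAR\ algorithm}\label{S:analysis}

We assume throughout that the parameters are admissible. Thresholds $t$ are always integers. For $F\subseteq\cA$, let
\[ \Act(F,t)=\{a\in\cA\mid h(F\cup\{a\})>t\}\;,\qquad z_q(F,t)=\Pr\bigl[h(F\cup\rs\cA q)>t\bigr]\;. \]
The actions of $\Act(F,t)$ are the \emph{active} ones, i.e., those used by some vertex of $\vH_F$ above the threshold. The quantity $z_q$ plays the same role for random sets of actions.

\begin{definition}[Potential]
For a set $F$ that is contained in some vertex, let
\[ \Psi(F,t)\;=\;\frac1k\left[(n-|F|)\;+\;|\Act(F,t)|\;+\;\sum_{j=1}^s\left(2n+\frac{\ln z_{q_j}(F,t)}{q_j}\right)\right]. \]
A call $\Solve_r(J,\ba)$ is \emph{justified} if $\Psi(J,f(\ba))\le r$.
\end{definition}

Each of the $s+2$ terms in the brackets is non-increasing in $F$ and in $t$. If $h(F)\le t$, then $\Psi(F,t)=-\infty$. If $h(F)>t$, then $z_q(F,t)\ge\Pr[\rs\cA q=\emptyset]=e^{-2nq}$, and hence $0\le\Psi(F,t)\le r_0$. In particular, the initial call is justified. The algorithm also makes many unjustified calls. We need no guarantee for them.

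The goal of this section is the following theorem.

\begin{theorem}\label{T:success}
A justified call of $\Solve$ fails with probability at most $2^{-n^2}$.
\end{theorem}

The proof is by induction on $r$. If $r<0$ and the call is justified, then $h(J)\le f(\ba)$, so $\ba$ is the sink and is returned. For the rest of this section and the next one, fix a justified call $\Solve_r(J,\ba)$ that reaches step~2, together with its $\bb$ and $V$, and assume the theorem for smaller budgets.

Let $t_0=f(\ba)$. Every $F\subseteq\bb$ satisfies $h(F)\ge f(\bb)>t_0$. For $J\subseteq F\subseteq\bb$ and $t\ge t_0$, define the \emph{drop}
\[ D(F,t)\;=\;\Psi(J,t_0)-\Psi(F,t)\;. \]
It is non-negative, non-decreasing in $F$ and $t$, and infinite for $t\ge h(F)$. By definition,
\begin{equation}\label{eq:just}
D(F,f(\bu))\ge x\quad\Longrightarrow\quad \Solve_{r-x}(F,\bu)\text{ is justified.}
\end{equation}
Since every term of the potential is monotone, we also have, for $1\le j\le s$,
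\begin{equation}\label{eq:drop}
D(F,t)<x\quad\Longrightarrow\quad z_{q_j}(F,t)\;\ge\;e^{-q_jkx}\,z_{q_j}(J,t_0)\;.
\end{equation}

\subsection{Two lemmas on random sets}

The potential uses random subsets of $\cA$, while the algorithm can only fix actions of $V$. We therefore define, for any $F\subseteq\cA$,
\[ \zeta_q(F,t)\;=\;\Pr\bigl[h(F\cup\rs Vq)>t\bigr]\;. \]
The first lemma turns the relative bound~\eqref{eq:drop} on $z_q$ into an absolute bound on $\zeta_q$, provided that most of a random subset of $V$ has been fixed.

\begin{lemma}\label{L:anchor}
Let $0<p\le\min\{q,\frac12\}$ and $\kappa>0$. Let $\sigma\ge0$ be an integer, and let $c\ge\frac{2q}p\bigl(\kappa+(\sigma+1)\ell\bigr)$. With probability at least $1-\frac1n$, the set $I=\rs Vp$ has the following property. For every $S\subseteq I$ with $|S|\le\sigma$, every $F\supseteq J\cup(I\sm S)$, every $t\ge t_0$ and every integer $x\ge1$,
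\[ z_q(F,t)\ge e^{-\kappa x}z_q(J,t_0)\quad\Longrightarrow\quad\zeta_q(F,t)\ge e^{-cx}\;. \]
\end{lemma}

The second lemma turns a bound on $\zeta_q$ into a small set of actions that it suffices to release. It is important that it holds for all $S$ and $t$ simultaneously.

\begin{lemma}\label{L:few}
Let $J\subseteq F\subseteq\bb$, let $0<p\le\frac12$, and let $q=\ell^3p$. With probability at least $1-\frac1n$, the set $I=\rs Vp$ has the following property. For every $S\subseteq I$, every $t$ and every integer $\kappa\ge\ell^2$ such that $\zeta_q(F\cup(I\sm S),t)\ge e^{-\kappa}$, there is a set $T\subseteq S$ with
\[ |T|\le\kappa\qquad\text{and}\qquad h(F\cup(I\sm T))>t\;. \]
\end{lemma}

Both lemmas are proved in Section~\ref{S:lemmas}. We next describe the inputs on which the stages are guaranteed to work.

\begin{definition}[Good sets]
Let $J\subseteq F\subseteq\bb$. For $1\le j\le s$, the set $F$ is \emph{$j$-good} if for all $F\subseteq F'\subseteq\bb$, all $t\ge t_0$ and all integers $x\ge1$,
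\[ D(F',t)<x\quad\Longrightarrow\quad\zeta_{q_j}(F',t)\ge e^{-c_jx}\;. \]
It is \emph{$(s+1)$-good} if $|F\sm J|\ge k$.
\end{definition}

\begin{corollary}\label{C:good}
Let $0\le j\le s$ and $I=\rs V{p_j}$. With probability $1-o(1)$, every set $F$ with $J\subseteq F\subseteq\bb$ and $|I\sm F|\le\sigma_j$ is $(j+1)$-good.
\end{corollary}

\begin{proof}
For $j<s$, apply Lemma~\ref{L:anchor} with $p=p_j$, $q=q_{j+1}$, $\kappa=q_{j+1}k$, $\sigma=\sigma_j$ and $c=c_{j+1}$, and use~\eqref{eq:drop}. For $j=s$, the size of $I$ is binomial with mean at least $\frac34p_s\cdot\frac23n=\frac12\ell k$. By Chebyshev's inequality, $|I|\ge2k$ with probability $1-o(1)$. In that case $|F\sm J|\ge|I|-\sigma_s\ge k$.
\end{proof}

\subsection{The stages}

\begin{lemma}\label{L:stage}
Let $1\le j\le s+1$. If $F$ is $j$-good, then $\Stage_j(F)$ fails with probability at most $2^{-n^2}$.
\end{lemma}

\begin{proof}
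We use downward induction on $j$. For $j=s+1$, the first term of the potential gives $D(F,f(\bb))\ge1$, so the call $\Solve_{r-1}(F,\bb)$ is justified.

Let $j\le s$ and write $c=c_j$. It suffices to show that one attempt succeeds with probability at least~$\frac12$. We say that an \emph{error} occurs if the attempt makes a justified call of $\Solve$ that fails, or a call of $\Stage_{j+1}$ on a $(j+1)$-good set that fails. An attempt directly makes at most $2n(3^n+1)+2$ calls. By the two induction hypotheses, an error occurs with probability $o(1)$.

With probability $1-o(1)$, the set $I$ sampled by the attempt satisfies both Corollary~\ref{C:good} and Lemma~\ref{L:few} with $p=p_j$. Fix such an $I$. Every set $F_S$ passed to $\Stage_{j+1}$ is then $(j+1)$-good.

\medskip\noindent\emph{Small sets that guarantee a drop.}
We claim that for every $U\subseteq I$ and every integer $x\ge1$ there is a set $T_x(U)$ with
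\begin{equation}\label{eq:T}
T_x(U)\subseteq U\;,\qquad |T_x(U)|\le cx\;,\qquad D\bigl(F_U,\,h(F_{T_x(U)})\bigr)\ge x\;.
\end{equation}
If $D(F_U,t_0)\ge x$, take the empty set. Otherwise, let $t$ be the largest threshold with $D(F_U,t)<x$. As $F$ is $j$-good, $\zeta_{q_j}(F_U,t)\ge e^{-cx}$. Lemma~\ref{L:few} gives $T\subseteq U$ with $|T|\le cx$ and $h(F_T)>t$, and the maximality of $t$ gives $D(F_U,h(F_T))\ge x$. We fix one choice of $T_x(U)$ for each $U$ and $x$.

\medskip\noindent\emph{Easy candidates are resolved.}
Let $g=\lceil\log_2c\rceil$, so that $g+1\le2\ell$. Consider a round in which the set $S$ is drawn. Call a candidate $C$ \emph{easy} if
\[ |T_x(S\cup C)\sm S|\;\le\;x/4\qquad\text{for }x=1,2,4,\ldots,2^g\;. \]
We show that, unless an error occurs, every easy candidate $C$ is resolved in this round. Let
\[ C_i=\bigcup_{i'=0}^{i}\bigl(T_{2^{i'}}(S\cup C)\sm S\bigr)\quad(0\le i\le g)\;,\qquad C_{g+1}=C\;. \]
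Then $\emptyset=C_0\subseteq C_1\subseteq\cdots\subseteq C_{g+1}=C$, and $|C_{i+1}|\le2^i$ for $0\le i\le g$. The set $C_0$ is resolved by the call of $\Stage_{j+1}$. Suppose that $C_i$ is resolved and that $C_{i+1}\ne C_i$. Let $T=T_{2^i}(S\cup C)$. Since $T\subseteq S\cup C_i$, we have $f(\bu(C_i))=h(F_{S\cup C_i})\ge h(F_T)$. Also, $F_{S\cup C_{i+1}}\supseteq F_{S\cup C}$. By monotonicity and~\eqref{eq:T},
\[ D\bigl(F_{S\cup C_{i+1}},\,f(\bu(C_i))\bigr)\;\ge\;D\bigl(F_{S\cup C},\,h(F_T)\bigr)\;\ge\;2^i\;\ge\;|C_{i+1}|\;. \]
By~\eqref{eq:just}, the call made for the pair $C_i\subsetneq C_{i+1}$ is justified, so $C_{i+1}$ is resolved. By induction on $i$, so is~$C$.

\medskip\noindent\emph{In expectation, at least half of the candidates are easy.}
Condition on the history before the round. Let $\rho=16\ell c$, let $B_1,\ldots,B_{\rho+1}$ be independent uniform members of $\cC$, and let $U$ be their union. For each $x$, the $\rho+1$ sets
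\[ T_x(U)\sm\bigcup_{i'\ne i}B_{i'}\;,\qquad 1\le i\le\rho+1\;, \]
are disjoint subsets of $T_x(U)$, and their sizes are identically distributed. Taking $S=B_1\cup\cdots\cup B_\rho$ and $C=B_{\rho+1}$, we obtain
\[ \E\,|T_x(S\cup C)\sm S|\;\le\;\frac{cx}{\rho+1}\;. \]
By Markov's inequality and a union bound over $x$, the probability that $C$ is not easy is at most $(g+1)\cdot4c/(\rho+1)\le\frac12$.

\medskip\noindent\emph{Conclusion.}
Let $Y_i$ be the size of $\cC$ after $i$ rounds if no error has occurred so far, and $0$ otherwise. We have shown that $\E Y_{i+1}\le\frac12\E Y_i$. Since $Y_0\le2^n$, we get $\E Y_{2n}\le2^{-n}$. Altogether, with probability $1-o(1)$, the set $I$ has the two required properties, no error occurs, and every candidate is resolved in some round.

In that case the candidate $C^*=T_1(I)$ is resolved, so the list contains a vertex of value $h(F_{S\cup C^*})\ge h(F_{C^*})$, for some $S$. After merging, it still contains a vertex $\bu\supseteq F$ with $f(\bu)\ge h(F_{C^*})$. As $F_I=F$, we get $D(F,f(\bu))\ge1$ from~\eqref{eq:T}. The call $\Solve_{r-1}(F,\bu)$ is therefore justified, and the attempt succeeds.
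\end{proof}

\subsection{Releasing the first sample}

The remaining step is the familiar argument about frozen states.

\begin{proof}[Proof of Theorem~\ref{T:success}]
It suffices to show that one attempt in step~3 of $\Solve_r(J,\ba)$ succeeds with probability at least $\frac12$. For $J\subseteq F\subseteq\bb$, let
\[ W(F)=\{a\in V\mid D(F,h(F\cup\{a\}))<1\}\;. \]
We claim that $|W(F)|<k$. Suppose that $W(F)$ is nonempty, and let $t$ be the maximum of $h(F\cup\{a\})$ over $a\in W(F)$. No action of $W(F)$ is in $\Act(F,t)$. All of them are in $\Act(J,t_0)$, as witnessed by~$\bb$. Since $\Act(F,t)\subseteq\Act(J,t_0)$, we get $|W(F)|/k\le D(F,t)<1$, as claimed.

Given $d=|I|\le n/3$ and $a_1,\ldots,a_{i-1}$, the action $a_i$ is uniform among at least $n/3$ actions. It thus lies in $W(J_{i-1})$ with probability at most $3k/n$. As $\E d\le p_0n$, the probability that $a_i\in W(J_{i-1})$ for some $i$ is at most
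\[ \Pr[d>n/3]+\frac{3k}n\,\E d\;\le\;3p_0+3p_0k\;=\;o(1)\;. \]
If this does not happen, all the calls $\Solve_{r-1}(J_{i-1},\bu_i)$ are justified, because $f(\bu_i)=h(J_{i-1}\cup\{a_i\})$. By Corollary~\ref{C:good}, the set $J_d=J\cup I$ is $1$-good with probability $1-o(1)$. Lemma~\ref{L:stage} and the induction hypothesis now show that the attempt succeeds with probability $1-o(1)$.
\end{proof}

\section{Proofs of the two lemmas on random sets}\label{S:lemmas}

\subsection{Proof of Lemma~\ref{L:an chor}}

We use a classical inequality for monotone events (see, e.g.,~\cite[Chapter~2]{Gri99}). If a family $\mathcal D$ of subsets of $V$ is closed under taking subsets, and $\gamma\ge1$, then
\begin{equation}\label{eq:mono}
\Pr[\rs V{\gamma q}\in\mathcal D]\;\le\;\Pr[\rs Vq\in\mathcal D]^\gamma\;.
\end{equation}
To see this, use induction on $|V|$. Let $\alpha\ge\beta$ be the probabilities of $\mathcal D$ at rate $q$, given that one particular element is absent or present, respectively, and let $u=e^{-q}$. By induction, the left-hand side is at most $u^\gamma\alpha^\gamma+(1-u^\gamma)\beta^\gamma$. This is at most $(u\alpha+(1-u)\beta)^\gamma$, because the convex function $y\mapsto y^\gamma$ increases at least as much on the interval of length $u(\alpha-\beta)$ starting at $\beta$ as on the one starting at $u\beta$.

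Let $R=\rs{(\cA\sm V)}q$, so that
\begin{equation}\label{eq:split}
z_q(F,t)\;=\;\E_R\,\zeta_q(F\cup R,t)\;.
\end{equation}
Put $z_0=z_q(J,t_0)>0$ and $y=\frac qp\bigl(\kappa+(\sigma+1)\ell\bigr)$. Fix an integer $x\ge1$. Call $R$ \emph{far} if $\zeta_q(J\cup R,t_0)\le e^{-yx}$, and \emph{near} otherwise. For $Z\subseteq V$, let
\[ \phi(Z)\;=\;\E_R\bigl[\mathbf 1_{R\text{ far}}\cdot\zeta_q(J\cup R\cup Z,t_0)\bigr]\;. \]
By~\eqref{eq:mono} with $\gamma=1+p/q$,
\[ \E_I\,\phi(I)\;=\;\E_R\bigl[\mathbf 1_{R\text{ far}}\cdot\zeta_{q+p}(J\cup R,t_0)\bigr]\;\le\;e^{-yxp/q}\,z_0\;. \]
For disjoint $Z,S\subseteq V$ we have
\begin{equation}\label{eq:odds}
\Pr[I=Z\cup S]\;=\;(e^p-1)^{|S|}\,\Pr[I=Z]\;,
\end{equation}
where $e^p-1\le2p\le1$. There are at most $(n+1)^\sigma\le e^{\sigma\ell}$ sets $S\subseteq V$ with $|S|\le\sigma$. Hence
\[ \E_I\sum_{S\subseteq I,\;|S|\le\sigma}\phi(I\sm S)\;\le\;e^{\sigma\ell}\,\E_I\,\phi(I)\;\le\;e^{-\kappa x-\ell x}\,z_0\;. \]
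By Markov's inequality, with probability at least $1-2e^{-\ell x}$,
\begin{equation}\label{eq:far}
\phi(I\sm S)\;\le\;\tfrac12e^{-\kappa x}z_0\qquad\text{for all }S\subseteq I\text{ with }|S|\le\sigma\;.
\end{equation}
As $\sum_{x\ge1}2e^{-\ell x}\le\frac1n$, this holds for all $x$ at once with probability at least $1-\frac1n$.

Assume that it does. Let $S,F,t,x$ be as in the lemma, with $z_q(F,t)\ge e^{-\kappa x}z_0$. By monotonicity and~\eqref{eq:far}, the far sets contribute at most $\frac12e^{-\kappa x}z_0$ to~\eqref{eq:split}. The near sets contribute at most $\Pr[R\text{ near}]\cdot\zeta_q(F,t)$. Applying~\eqref{eq:split} to $(J,t_0)$ gives $z_0\ge e^{-yx}\Pr[R\text{ near}]$. Therefore
\[ \tfrac12e^{-\kappa x}z_0\;\le\;e^{yx}z_0\,\zeta_q(F,t)\;. \]
Since $y\ge\kappa+1$ and $c\ge2y$, we get $\zeta_q(F,t)\ge e^{-2yx}\ge e^{-cx}$. \qed

\subsection{Proof of Lemma~\ref{L:few}}

The idea is to put the actions of $S$ back one at a time, paying for each with a small decrease of the rate $q$. If this process gets stuck, the actions that were not put back all lie in a small set that is determined by the rest of $I$. This is unlikely when there are many of them.

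For $Z\subseteq V$, abbreviate $\xi_{q'}(Z,t)=\zeta_{q'}(F\cup Z,t)$. This equals $1$ for $t\le t_0$ and $0$ for large $t$. So for $0<\lambda\le1$ there is a largest threshold $\tau$ with $\xi_{q'}(Z,\tau)\ge\lambda$. We denote it by $\tau(Z,q',\lambda)$. Let
\[ \beta=\frac q{2n\ell}\;,\qquad\delta_d=\beta\left\lceil\frac nd\right\rceil\quad(1\le d\le n)\;. \]

\medskip\noindent\emph{The process.}
Given $I$, and $S,t,\kappa$ as in the lemma, start from the triple $(Z,q',\lambda)=(I\sm S,\,q,\,e^{-\kappa})$. At each step, let $d=|I\sm Z|$ and $\tau=\tau(Z,q',\lambda)$. If $d\le\kappa$, stop. Otherwise:
\begin{enumerate}
\item[(a)] If $\xi_{q'-\delta_d}(Z,\tau)\ge e\lambda$, move to $(Z,\;q'-\delta_d,\;e\lambda)$.
\item[(b)] If not, and some $a\in I\sm Z$ has $\xi_{q'-\delta_d}(Z\cup\{a\},\tau)\ge e^{-1/n}\lambda$, move to $(Z\cup\{a\},\;q'-\delta_d,\;e^{-1/n}\lambda)$.
\item[(c)] If neither move applies, the process is \emph{stuck}.
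\end{enumerate}
Both moves keep $\lambda\le1$, and neither decreases $\tau$. Initially $\tau\ge t$, so $\tau\ge t$ throughout.

We check that the rate $q'-\delta_d$ is never negative. Moves of type~(b) decrease $\ln\lambda$ by at most $1$ in total, so there are at most $\kappa+1$ moves of type~(a). Each has $d\ge\kappa+1$, so together they decrease the rate by at most $2n\beta$. The moves of type~(b) made so far, and the step under consideration, have distinct values of $d$. They account for at most $\sum_{d=1}^n2n\beta/d\le2n\beta(1+\ln n)$. The total is at most $2n\ell\beta=q$.

If the process stops with $d\le\kappa$, let $T=I\sm Z\subseteq S$. Then $\xi_{q'}(Z,\tau)\ge\lambda>0$, so $h(F\cup Z)>\tau\ge t$, as required. It remains to show that, with probability at least $1-\frac1n$, no choice of $S,t,\kappa$ makes the process get stuck.

\medskip\noindent\emph{Stuck triples.}
At a stuck triple we have $n\ge d>\kappa\ge\ell^2$. The rate $q'$ is a multiple of $\beta$ in $[\delta_d,q]$, and $\lambda=e^{-i/n}$ for an integer $0\le i\le n(\kappa+1)\le n^2$. Fix values $d,q',\lambda$ of this form.

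Consider any $Z\subseteq V$ for which the condition in~(a) fails, where $\tau=\tau(Z,q',\lambda)$, and define
\[ B(Z)\;=\;\bigl\{a\in V\bigm|\xi_{q'-\delta_d}(Z\cup\{a\},\tau)<e^{-1/n}\lambda\bigr\}\;. \]
This definition does not refer to $I$, $S$, $t$ or $\kappa$. We have $\xi_{q'}(Z,\tau)=\E\,\xi_{q'-\delta_d}(Z\cup\rs V{\delta_d},\tau)$. Distinguishing whether or not $\rs V{\delta_d}$ meets $B(Z)$, we get
\[ \lambda\;\le\;\xi_{q'}(Z,\tau)\;\le\;e^{-\delta_d|B(Z)|}\cdot e\lambda\;+\;e^{-1/n}\lambda\;. \]
Hence $e^{-\delta_d|B(Z)|}\ge(1-e^{-1/n})/e\ge1/(2en)\ge e^{-\ell}$, and so
\[ |B(Z)|\;\le\;\frac{\ell}{\delta_d}\;\le\;\frac{2\ell^2d}q\;=\;\frac{2d}{\ell p}\;. \]

If the process gets stuck with the values $d,q',\lambda$, then $I=Z\cup T$ for such a set $Z$ and some $T\subseteq B(Z)\sm Z$ with $|T|=d$. By~\eqref{eq:odds}, the probability that $I$ has this form is at most
\[ \sum_Z\Pr[I=Z]\binom{|B(Z)|}d(2p)^d\;\le\;\left(\frac{4e}{\ell}\right)^d\;\le\;2^{-d}\;. \]
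Summing over $q'$, $\lambda$ and $d>\ell^2$ gives at most $(2n\ell+1)(n^2+1)\,2^{-\ell^2}\le\frac1n$. \qed

\section{Solving the recurrences}\label{S:rec}

\subsection{The number of calls}

\begin{lemma}\label{L:cost}
Let $c=\max_jc_j$. A call $\Solve_{r_0}(\emptyset,\ba)$ solves at most $n^{O(n/k+c)}$ small subcubes, and makes at most $n^{O(n/k+c)}$ further queries.
\end{lemma}

\begin{proof}
One call of $\Solve_r$ performs at most $n^2(2n^3)^j$ rounds of $\Stage_j$, not counting those of its recursive calls. In one round there are at most $(2n)^i$ pairs $C'\subsetneq C$ with $|C|=i$. As $s$ is constant, there is thus a bound $M=n^{O(1)}$ such that $\Solve_r$, together with its stages, makes at most $M(2n)^i$ calls of $\Solve_{r-i}$ for each $1\le i\le c$, and no other calls of $\Solve$.

Let $N_r$ be the largest possible number of calls of $\Solve$ in the recursion tree of $\Solve_r$, where small subcubes are treated as black boxes. Then $N_r=1$ for $r<0$, and
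\[ N_r\;\le\;1+M\sum_{i=1}^c(2n)^iN_{r-i}\;,\qquad r\ge0\;. \]
Let $K=8nM$. Then $M\sum_{i\ge1}(2n/K)^i\le\frac12$, and induction gives $N_r\le K^{r+c}$ for all $r\ge-c$.

In its first step, each call makes one query and solves at most one small subcube. The vertex that it returns is put on at most one of the lists kept by the stages of its caller, and merging a list solves at most one small subcube per entry. So there are at most $N_{r_0}$ queries and $2N_{r_0}$ small subcubes.
\end{proof}

\subsection{The parameters}

We want $k$ to be as large as possible. The choice below balances the two terms $q_jk$ and $\sigma_{j-1}$ in~\eqref{eq:params}, up to powers of $\ell$. Define
\[ \alpha_0=0\;,\qquad\alpha_1=1\;,\qquad\alpha_{j+1}=4\alpha_j-2\alpha_{j-1}\;,\qquad\gamma_s=\frac{\alpha_{s+1}-\alpha_s}{2\alpha_{s+1}-\alpha_s}\;. \]
The sequence $\alpha_j$ begins $0,1,4,14,48,\ldots$, and $\alpha_{j+1}\ge2\alpha_j$ for all $j$. Explicitly,
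\[ \alpha_j\;=\;\frac{(2+\sqrt2)^j-(2-\sqrt2)^j}{2\sqrt2}\;. \]
Hence $\alpha_{s+1}/\alpha_s\to2+\sqrt2$, and
\begin{equation}\label{eq:limit}
\lim_{s\to\infty}\gamma_s\;=\;\frac{1+\sqrt2}{3+2\sqrt2}\;=\;\sqrt2-1\;.
\end{equation}

\begin{lemma}\label{L:params}
For fixed $s\ge1$ and large $n$, there are admissible parameters with
\[ \max_jc_j\;\le\;n/k\;\le\;n^{\gamma_s}(\ln n)^{O(1)}\;. \]
\end{lemma}

\begin{proof}
Let $\theta_0=1$ and $\theta_j=2\theta_{j-1}+10$. Define $w$, $k$ and $p_j$ by
\[ n=\ell^{2\theta_s+2}\,w^{2\alpha_{s+1}-\alpha_s}\;,\qquad k=\ell^{\theta_s}w^{\alpha_{s+1}}\;,\qquad p_j=\frac{w^{\alpha_j}}{\ell k}\;. \]
For large $n$ we have $w\ge1$. The rates are then non-decreasing, $p_0=1/(\ell k)$, and
\[ p_s\;=\;\ell^{-\theta_s-1}w^{\alpha_s-\alpha_{s+1}}\;=\;\frac{\ell k}n\;\le\;\frac12\;. \]
This proves~\eqref{eq:rates}.

We show by induction that $\sigma_j+1\le\ell^{\theta_j}w^{\alpha_{j+1}}$. This is clear for $j=0$. For $j\ge1$ we have $q_j/p_{j-1}=\ell^3w^{\alpha_j-\alpha_{j-1}}$ and $q_jk=\ell^2w^{\alpha_j}$. By~\eqref{eq:params} and the induction hypothesis,
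\[ c_j\;\le\;5\,\ell^{\theta_{j-1}+4}\,w^{2\alpha_j-\alpha_{j-1}}\;. \]
For large $n$ it follows that
\[ \sigma_j+1\;\le\;401\,\ell^{2\theta_{j-1}+9}\,w^{4\alpha_j-2\alpha_{j-1}}\;\le\;\ell^{\theta_j}w^{\alpha_{j+1}}\;. \]
In particular, $\sigma_j\le k$ for all $j\le s$, so the parameters are admissible.

Finally, $n/k=\ell^{\theta_s+2}w^{\alpha_{s+1}-\alpha_s}\le\ell^{\theta_s+2}n^{\gamma_s}$. Since $\alpha_{s+1}\ge2\alpha_s$, we also have $c_j\le\sqrt k\le n/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By~\eqref{eq:limit}, we can fix $s$ with $\gamma_s<\sqrt2-1+\varepsilon$. Let $Q(n)$ be the largest expected number of queries made by \SAR\ on a binary AUSO with at most $n$ states, including a final query to the sink. By Theorem~\ref{T:success}, the initial call is made at most twice in expectation. Lemmas~\ref{L:cost} and~\ref{L:params} give, for large $n$,
\[ Q(n)\;\le\;\exp\bigl(n^{\gamma_s}(\ln n)^{O(1)}\bigr)\cdot Q(\lfloor2n/3\rfloor)\;. \]
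Unrolling this recurrence and summing a geometric series, we get $\ln Q(n)\le n^{\gamma_s}(\ln n)^{O(1)}$. By Lemma~\ref{L:reduce}, the sink of an AUSO with $n$ states and $m$ actions can be found using
\[ O(n\ln m)\cdot Q(n)^{\lceil\log_2(2n^2+1)\rceil}\;\le\;e^{O(n^{\sqrt2-1+\varepsilon})}\cdot\ln m \]
queries in expectation.
\end{proof}

\section{Concluding remarks}\label{S:concl}

We lowered the exponent of $n$ in the subexponential bound for AUSOs from $\frac12$ to $\sqrt2-1+\varepsilon$, for any number of actions. The result is asymptotic. The hidden constants are large, and we did not try to optimize them.

We do not claim that $\sqrt2-1$ is optimal. The natural target for our method is the exponent $\frac13$, which we were not able to reach. The polynomial loss occurs in Lemma~\ref{L:anchor}, which has to allow for a vertex $\bb$ that is atypical of the vertices above the current threshold. Without this loss, $c_s$ would be about $k^2/n$, and the condition $\sigma_s\le k$ would allow $k$ to be about $n^{2/3}$.

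The gap between our bound and the $n^{\Omega(\log n)}$ lower bound of~\cite{BDM26} remains large. It would also be interesting to know whether a pivoting rule, which has to follow a single directed path, can achieve an exponent below $\frac12$.

\end{document}
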